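\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dK}{\boldsymbol{d}_{Kol}}

\title{Normal approximation for the quadratic transport cost of uniform samples in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the fluctuations of the squared $2$-Wasserstein distance between the uniform distribution on the $d$-dimensional cube or torus and the empirical measure of $n$ points drawn from it, for all $d\geq5$. The variance is asymptotic to $\sigma_d^2n^{-1-4/d}$, with the same $\sigma_d^2\in(0,\infty)$ for both spaces, and the limit law is Gaussian. After standardization, the Kolmogorov distance to the normal law is at most of order $n^{2/d-1/2}$, up to logarithmic factors. The proof combines a second order Poincar\'e inequality with a stabilization property of the transport cost: its second order differences decay like the Newtonian kernel. A coupling argument gives a polynomial rate for the convergence of the variances.
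\end{abstract}

\section{Introduction}

Let $\mathfrak m$ be the uniform distribution on $[0,1]^d$ or on the flat torus $(\R/\mathbb Z)^d$, and let $\mathfrak m_n$ be the empirical measure of $n$ independent points with law $\mathfrak m$. We study the statistic
\[
H_n:=W_2^2(\mathfrak m_n,\mathfrak m)=\min_\pi\int|x-y|^2\,\pi(dx,dy),
\]
where $\pi$ runs through the couplings of $\mathfrak m_n$ and $\mathfrak m$. This is the one-sample version of the random matching problem of \cite{AKT}. Its first order behavior is known. For $d\ge3$ the sequence $n^{2/d}\E H_n$ has a positive finite limit, see \cite{BB,DSS,GT}, and the planar asymptotics were found in \cite{AST}.

Much less is known about the limit law of $H_n$. For $d=1$ see \cite{dBGU}. The central limit theorem of \cite{dBL} applies to $\sqrt n\,(W_2^2(\mathfrak m_n,\nu)-\E W_2^2(\mathfrak m_n,\nu))$ in every dimension, but its limit is zero for $\nu=\mathfrak m$. Recently Feng and Mordant \cite{FM} treated the fluctuations of the quadratic matching cost on the torus in dimensions two, three and four. Gaussian fluctuations of other optimization problems are the subject of the recent papers \cite{Mo,Su}. For $d\geq5$ we know of no limit law for $H_n$ and of no result identifying the order of its variance. The Poincar\'e inequality for $\mathfrak m$ only gives $\Var H_n=O(n^{-1-2/d})$.

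There is a heuristic reason for a change of behavior after dimension four. The linearization of the Monge--Amp\`ere equation proposed in \cite{CLPS} replaces $H_n$ by a quadratic form in the Fourier coefficients of $\mathfrak m_n$. The variance of this form is of order $n^{-2}\sum_{0<|k|\le n^{1/d}}|k|^{-4}$. For $d\ge5$ the sum is dominated by wavelengths comparable to the spacing of the points, where linearization is not accurate.

We settle the case $d\geq5$ by proving that
\[
n^{1/2+2/d}(H_n-\E H_n)\longrightarrow N(0,\sigma_d^2)
\]
in distribution, with $\sigma_d^2\in(0,\infty)$ and with rates of convergence (Theorems \ref{thm:limit} and \ref{thm:exact}).

Our strategy is the one used by Schulte and Yukich \cite{SY} for stabilizing statistics, which builds on \cite{LPS,LSY}. A second order Poincar\'e inequality reduces normal approximation with the exact variance to bounds on first and second order differences. A separate coupling with stationary input then compares the exact and the asymptotic variance. The theorems of \cite{SY} do not apply to $H_n$, since moving one point changes the optimal transport map at arbitrarily large distances. We replace their exponential stabilization by a polynomial estimate. In units of the typical spacing, two points at distance $\rho$ interact with strength at most $\rho^{2-d}$, up to logarithmic factors (Theorem \ref{thm:stab}). This kernel is not integrable. Its integral over the sample region is of order $n^{2/d}$, which is $o(\sqrt n)$ exactly when $d\geq5$, and this turns out to be enough.

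Section \ref{sec:main} contains the notation and the results. The stabilization estimate is derived in Section \ref{sec:stab}. In Section \ref{sec:proofs} we prove the limit theorems, assuming the convergence of the variances, which is shown in Section \ref{sec:var}.

\section{Main results}\label{sec:main}

\subsection{Notation and definitions}

\noindent{\bf Rescaling.} Throughout, $d\ge5$ and $L:=n^{1/d}$. Let $D$ be the cube $[0,L]^d$ or the torus $(\R/L\mathbb Z)^d$, with distance $|x-y|$ and closed balls $B(x,\rho)$. For a measure $\mu$ on $D$ of total mass $n$, let $F(\mu)$ be the minimal quadratic cost of transporting Lebesgue measure on $D$ to $\mu$. Put $f(x_1,\dots,x_n):=F(\sum_i\delta_{x_i})$. If $X=(X_1,\dots,X_n)$ consists of independent uniform points of $D$, then $F_n:=f(X)$ is distributed as $n^{1+2/d}H_n$.

\medskip
\noindent{\bf Constants.} By $C$ and $c$ we denote positive constants depending only on $d$, and by $K$ a quantity of the form $C(\log n)^C$. They may change from one occurrence to the next. In the proofs $n$ is assumed large. The kernel $g(x,y):=(1+|x-y|)^{2-d}$ on $D$ satisfies
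\begin{equation}\label{eq:g}
g\geq cL^{2-d},\qquad \int_Dg(x,y)\,dy\le CL^2,\qquad\int_Dg(x,y)^{d/(d-2)}\,dy\le K.
\end{equation}
Moving an argument by a distance at most $K$ changes $g$ by a factor at most $K$.

\medskip
\noindent{\bf Difference operators.} Let $X'$ be an independent copy of $X$. For $A\subset[n]:=\{1,\dots,n\}$, let $X^A$ be obtained from $X$ by replacing $X_i$ with $X_i'$ for $i\in A$. For $j\notin A$ and $k\ne j$ put
\[
\Delta_jf(X^A):=f(X^A)-f(X^{A\cup\{j\}}),\qquad \Delta_{j,k}f(X):=\Delta_jf(X)-\Delta_jf(X^{\{k\}}).
\]

\medskip
\noindent{\bf Laguerre cells.} We recall standard facts on semi-discrete transport, see \cite{AHA,KMT}. All point sets are taken in general position, which holds almost surely. Let $\mu=\sum_im_i\delta_{x_i}$ with $m_i>0$ and $\sum_im_i=n$. Weights $\psi=(\psi_i)$ define a potential and cells by
\[
\varphi(y):=\min_i\big(|y-x_i|^2-\psi_i\big),\qquad C_i:=\{y\in D:|y-x_i|^2-\psi_i=\varphi(y)\}.
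\]
There is exactly one $\psi$ such that every $C_i$ has volume $m_i$ and $\int_D\varphi=0$. We speak of the weights, potential and cells of $\mu$. It is optimal to send $C_i$ to $x_i$, and $F(\mu)=\sum_im_i\psi_i$. One always has $|\varphi|,|\psi_i|\le CL^2$.

Suppose that $C_i\subset B(x_i,L/10)$ for all $i$, so that the cells are convex polytopes also on the torus. For $i\ne j$ let $b_{ij}$ be the $(d-1)$-dimensional volume of $C_i\cap C_j$, and put
\[
c_{ij}:=\frac{b_{ij}}{2|x_i-x_j|},\qquad(\cL u)_i:=\sum_{j\ne i}c_{ij}(u_i-u_j),\qquad\cE(u):=\sum_{i<j}c_{ij}(u_i-u_j)^2 .
\]
If the weights move with velocity $u$, the facet $C_i\cap C_j$ moves with normal speed $(u_i-u_j)/(2|x_i-x_j|)$. The vector of cell volumes is continuously differentiable near $\psi$, with derivative $\cL$. The graph with edges $\{c_{ij}>0\}$ is connected. Hence, by the inverse function theorem, if the masses vary smoothly with fixed sum, the weights are continuously differentiable and
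\begin{equation}\label{eq:derivative}
\cL\dot\psi=\dot m,\qquad\sum_im_i\dot\psi_i=0,\qquad\dot F=\sum_i\dot m_i\psi_i .
\end{equation}

\subsection{Statements of the main results}

We write $\dK$ for the Kolmogorov distance and $N(0,\sigma^2)$ for a centered Gaussian random variable with variance $\sigma^2$. All results hold for the cube and for the torus.

\begin{theo}\label{thm:limit}
For every $d\geq5$ there is a constant $\sigma_d^2\in(0,\infty)$, the same for both spaces, such that for $n\geq3$,
\begin{itemize}
\item[(a)] $\big|n^{1+4/d}\Var H_n-\sigma_d^2\big|\le Cn^{-1/(20d^2)}$,
\item[(b)] $\dK\big(n^{1/2+2/d}(H_n-\E H_n),N(0,\sigma_d^2)\big)\le Cn^{-1/(20d^2)}$.
\end{itemize}
\end{theo}

As in \cite{SY}, the bound is better when the exact variance is used.

\begin{theo}\label{thm:exact}
For $d\geq5$ and $n\geq3$,
\[
\dK\bigg(\frac{H_n-\E H_n}{\sqrt{\Var H_n}},N(0,1)\bigg)\le C(\log n)^C\,n^{2/d-1/2}.
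\]
\end{theo}

The stabilization estimate behind these results reads as follows.

\begin{theo}\label{thm:stab}
Let $d\ge 5$. There is an event depending only on $X$, of probability at least $1-Ce^{-c(\log n)^2}$, on which almost surely, for all $j\ne k$,
\[
|\Delta_jf(X)|\le K,\qquad|\Delta_{j,k}f(X)|\le K\sum_{z\in\{X_j,X_j'\}}\ \sum_{z'\in\{X_k,X_k'\}}g(z,z').
\]
\end{theo}

\noindent{\em Remarks.} (i) (Origin of the methods.) Controlling differences by Green functions is a basic idea of quantitative stochastic homogenization \cite{GO}, and it was combined with second order Poincar\'e inequalities in \cite{No}. Here the coefficients $c_{ij}$ depend on the solution of the transport problem, so ellipticity has to be proved first. The spectral gap of $\cL$ was bounded through isoperimetry in \cite{KMT}. Our pointwise estimate adapts the truncation and iteration techniques of De Giorgi and Stampacchia \cite{St}. Our bound on the size of the cells belongs to the large-scale regularity theory of optimal transport developed in \cite{GHO,GH}. We prove it directly, by a compactness argument in the spirit of \cite{AL}.

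\smallskip
\noindent(ii) (Scope.) We do not claim that the rates are optimal, and we have not tried to optimize the exponent in Theorem \ref{thm:limit}. The proofs use that one of the two measures is continuous. They do not cover the matching of two samples.

\section{Stabilization of the transport cost}\label{sec:stab}

\subsection{The size of the cells}

We extend $\mu$ and $\varphi$ to $\R^d$, periodically for the torus and by successive reflections in the faces for the cube. The extensions are $2L$-periodic, and $\varphi$ has mean zero. The formula defining $\varphi$ remains valid on $\R^d$ if the minimum runs over all copies of the points, because no reflected copy of $x_i$ is closer than $x_i$ to a point of the cube. Thus $(|y|^2-\varphi(y))/2$ is convex. Its gradient is $y+v(y)$, where $v:=-\nabla\varphi/2$, and it pushes Lebesgue measure forward to the extension $\hat\mu$ of $\mu$.

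Let $p_\tau(y):=(4\pi\tau)^{-d/2}e^{-|y|^2/(4\tau)}$ and put
\[
\varphi_\tau:=p_\tau*\varphi,\qquad e_\tau:=p_\tau*\hat\mu-1,\qquad k_\tau(z,x):=(p_\tau*\hat\delta_x)(z),\qquad\lambda:=(\log n)^2 .
\]
The function $k_\tau$ is the periodic or Neumann heat kernel of $D$, and
\begin{equation}\label{eq:k}
\int_Dk_\tau(z,x)\,dx=1,\qquad0\le k_\tau\le C\tau^{-d/2}\quad(\tau\le L^2).
\end{equation}
We call $\mu$ {\em regular} if $\|e_\tau\|_\infty\le\lambda\tau^{-d/4}$ for all $\tau\geq1$. We call $X$ {\em good} if every measure on $D$ of mass $n$ that differs from $\sum_i\delta_{X_i}$ by at most $4$ in total variation norm is regular.

\begin{lemm}\label{lem:good}
The sample $X$ is good with probability at least $1-Ce^{-c\lambda}$.
\end{lemm}

\begin{proof}
Fix a small $\delta>0$. By \eqref{eq:k} and Bernstein's inequality, for $z\in D$ and $1\le\tau\le L^2$,
\[
\PP\Big(\Big|\sum_ik_\tau(z,X_i)-1\Big|>\delta\lambda\tau^{-d/4}\Big)\le2e^{-c\delta^2\lambda}.
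\]
The sum is $Cn$-Lipschitz in $(z,\tau)$, so a union bound over a grid of mesh $n^{-3}$ controls all these $(z,\tau)$ at once. A perturbation of total variation at most $4$ changes the sum by at most $C\tau^{-d/2}$. Hence, with the stated probability, all measures in question satisfy $\|e_\tau\|_\infty\le2\delta\lambda\tau^{-d/4}$ for $1\le\tau\le L^2$. Since $e_{L^2}$ is $2L$-periodic with mean zero, $\|e_\tau\|_\infty\le Ce^{-c\tau/L^2}\|e_{L^2}\|_\infty$ for $\tau\geq L^2$. Taking $\delta=\delta(d)$ small finishes the proof.
\end{proof}

All random variables whose moments we estimate are bounded by a power of $n$. Samples that are not good therefore contribute $O(n^{-q})$ for every $q$, and we omit such terms.

For a $2L$-periodic matrix field $S$ let $\cR_\tau S:=\sum_{a,b}\int_\tau^\infty\partial_a\partial_bp_s*S_{ab}\,ds$. This operator annihilates constants, and its Fourier multipliers at $k\neq0$ are $-k_ak_b|k|^{-2}e^{-\tau|k|^2}$. Its norm on periodic $L^2$-functions is thus at most $C$.

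\begin{prop}\label{prop:cells}
There is a number $\ell=C\lambda$ such that the cells of every regular $\mu=\sum_im_i\delta_{x_i}$ satisfy $C_i\subset B(x_i,\ell)$. Moreover $\|\varphi\|_\infty+\max_i|\psi_i|\le K$ and
\begin{equation}\label{eq:stress}
\Big\|\varphi_\tau-\cR_\tau(v\otimes v)+2\int_\tau^\infty e_s\,ds\Big\|_\infty\le K\tau^{-1/2},\qquad\tau\geq\ell^2.
\end{equation}
\end{prop}

\begin{proof}
We expand $1+e_s(z)=\int p_s(z-y-v(y))\,dy$ in $v$. The first order term is $-\operatorname{div}(p_s*v)=\frac12\partial_s\varphi_s$ by the heat equation. Hence $e_s=\frac12\partial_s\varphi_s+\varrho_s$, where
\[
\varrho_s(z):=\int_{\R^d}\int_0^1(1-t)\,\nabla^2p_s(z-y-tv(y))[v(y),v(y)]\,dt\,dy .
\]
As $\varphi_s\to0$ for $s\to\infty$, we obtain
\begin{equation}\label{eq:heat}
\varphi_\tau=2\int_\tau^\infty(\varrho_s-e_s)\,ds .
\end{equation}
Let $\ell_0:=\|v\|_\infty$. For $s\geq\ell_0^2$ we have $\int\sup_{|a|\le\ell_0}|\nabla^jp_s(y+a)|\,dy\le Cs^{-j/2}$, $j\in\{2,3\}$. This gives $|\varrho_s|\le C\ell_0^2/s$ and $|\nabla\varrho_s|\le C\ell_0^2s^{-3/2}$. For $s\geq2$, regularity gives $|\nabla e_s|=|\nabla p_{s/2}*e_{s/2}|\le C\lambda s^{-1/2-d/4}$. Differentiating \eqref{eq:heat}, we find
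\begin{equation}\label{eq:average}
\|p_\tau*v\|_\infty\le C_0\big(\ell_0^2\tau^{-1/2}+\lambda\big),\qquad\tau\geq\max\{2,\ell_0^2\},
\end{equation}
with $C_0=C_0(d)$.

Suppose that $\ell_0/\lambda\to\infty$ along some sequence of regular measures, where $n$ and $D$ may vary. Choose a point $y_0$ of differentiability of $\varphi$ with $|v(y_0)|\geq\ell_0/2$, and put $w(y):=v(y_0+\ell_0y)/\ell_0$. Then $|w|\le1$ and $y+w(y)=\nabla U(y)$ for a convex $U$ with $U(0)=0$. Along a subsequence, $U$ converges locally uniformly to a convex function $U_\infty$, and the gradients converge almost everywhere. For fixed $t>0$ and $z\in\R^d$, regularity yields
\[
\int p_t(z-\nabla U(y))\,dy=1+e_{t\ell_0^2}(y_0+\ell_0z)\longrightarrow1 .
\]
By dominated convergence, and letting $t\to0$ afterwards, $\nabla U_\infty$ preserves Lebesgue measure. The slopes that belong to the subdifferentials of two different points form a null set. Hence $\partial U_\infty(A)$ and $A$ have the same volume for every compact $A$. In other words, $U_\infty$ is an Alexandrov solution of $\det\nabla^2U_\infty=1$ on $\R^d$.

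By the J\"orgens--Calabi--Pogorelov theorem, every such solution is a quadratic polynomial, see \cite[Section 4.3]{Fi}. Since $|\nabla U_\infty(y)-y|\le1$, we get $\nabla U_\infty(y)=y+a$ for a fixed vector $a$. As $U_\infty$ is differentiable, $w(0)\to a$, so that $|a|\geq1/2$. Also $(p_t*w)(0)\to a$, and \eqref{eq:average} with $\tau=t\ell_0^2$ shows that $|a|\le C_0t^{-1/2}$ for all $t\geq1$. This is a contradiction. Thus $\ell_0\le\ell:=C\lambda$, where we take $C\geq1$. The inclusion $C_i\subset B(x_i,\ell)$ follows, because the cells in $\R^d$ are convex and have positive volume.

For $s\geq L^2$ we may write $\varrho_s$ as an integral over one period with the periodic heat kernel, which gives $|\varrho_s|\le C\ell^2L^{-2}e^{-cs/L^2}$. Since $d>4$, \eqref{eq:heat} now implies $\|\varphi_{\ell^2}\|_\infty\le C\ell^2\log n+C\lambda$. As $\varphi$ is $2\ell$-Lipschitz, $\|\varphi-\varphi_{\ell^2}\|_\infty\le C\ell^2$. This bounds $\varphi$, and also $\psi_i=|y-x_i|^2-\varphi(y)$, $y\in C_i$. Finally, for $s\geq\ell^2$, the function $\varrho_s$ differs from $\frac12\sum_{a,b}\partial_a\partial_bp_s*(v_av_b)$ by at most $C\ell^3s^{-3/2}$. Inserting this in \eqref{eq:heat} proves \eqref{eq:stress}.
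\end{proof}

For regular $\mu$ we record some consequences. If $c_{ij}>0$, then $|x_i-x_j|\le2\ell$. A convex subset of a ball of radius $\ell$ has surface area at most $C\ell^{d-1}$, so
\begin{equation}\label{eq:elliptic}
b_{ij}\le Kc_{ij},\qquad\sum_jb_{ij}\le K,\qquad\sum_jc_{ij}|x_i-x_j|^2\le K .
\end{equation}
Comparing $m_ig(x_i,z)$ with $\int_{C_i}g(y,z)\,dy$ and using \eqref{eq:g}, we also obtain
\begin{equation}\label{eq:sumg}
\sum_im_i\,g(x_i,z)\le KL^2,\qquad z\in D.
\end{equation}

\subsection{The Green function of the cell graph}

To replace a point we shall transfer its mass continuously to the new location. We must therefore allow a few cells of small volume. Put $\theta:=(d-1)/d$.

\begin{prop}\label{prop:green}
Let $\mu=\sum_im_i\delta_{x_i}$ be regular, with $m_i\in(0,1]$ for all $i$ and $m_i=1$ for all but at most four $i$. Let $m_*:=\min_im_i$. If $\cL u={\bf 1}_{\{i_+\}}-{\bf 1}_{\{i_-\}}$ and $\sum_im_iu_i=0$, then for all $i$,
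\[
|u_i|\le Km_*^{-\theta}\big(g(x_i,x_{i_+})+g(x_i,x_{i_-})\big).
\]
\end{prop}

\begin{proof}
Add a constant to $u$ so that $\{u>0\}$ and $\{u<0\}$ both have mass at most $n/2$. We show that then
\begin{equation}\label{eq:onesided}
u_i\le Km_*^{-\theta}g(x_i,x_{i_+}).
\end{equation}
The same argument applies to $-u$ and $i_-$. By \eqref{eq:sumg} the added constant is then at most $Km_*^{-\theta}L^{2-d}$ in absolute value, and the proposition follows from \eqref{eq:g}.

Call $i$ {\em full} if $m_i=1$. Let $\zeta=(\zeta_i)$ be nonnegative and supported in $\{u>0\}$, and let $\beta\in[2,3]$. We apply the $L^1$-Sobolev inequality on $D$ to the step function equal to $\zeta_i^\beta$ on $C_i$. This function vanishes on at least half of $D$, so the constant depends only on $d$. With the Cauchy--Schwarz inequality and \eqref{eq:elliptic} we get
\begin{equation}\label{eq:sobolev}
\Big(\sum_im_i\zeta_i^{\beta/\theta}\Big)^\theta\le C\sum_{i<j}b_{ij}|\zeta_i^\beta-\zeta_j^\beta|\le K\,\cE(\zeta)^{1/2}\Big(\sum_i\zeta_i^{2\beta-2}\Big)^{1/2}.
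\end{equation}

{\em Step 1: level sets.} For $t>0$ let $\mathcal N(t)$ be the number of full $i$ with $u_i\geq t$, and let $\zeta:=\min\{u_+,t\}$. Then $\cE(\zeta)\le\sum_i\zeta_i(\cL u)_i\le t$. Take $\beta=2(d-1)/(d-2)$, so that $\beta/\theta=2\beta-2=2d/(d-2)=:q$ and $\theta-1/2=1/q$. If $\mathcal N(t)\geq1$, then $\zeta$ attains its maximum at a full index, whence $\sum_i\zeta_i^q\le5\sum_im_i\zeta_i^q$. So \eqref{eq:sobolev} gives $t\,\mathcal N(t)^{1/q}\le Kt^{1/2}$, that is,
\begin{equation}\label{eq:level}
\mathcal N(t)\le Kt^{-d/(d-2)}.
\end{equation}
In particular $u_i\le K$ for all full $i$.

Next let $0\le t<t'\le\max u$ be such that $u$ takes no value in $(t,t')$, and let $S:=\{u>t\}$. Summing the equation for $u$ over $S$ gives $(t'-t)\sum_{i\in S,j\notin S}c_{ij}\le1$. By \eqref{eq:elliptic} and the first inequality in \eqref{eq:sobolev} for $\zeta={\bf1}_S$, the last sum is at least $m_*^\theta/K$. Hence $t'-t\le Km_*^{-\theta}$. As at most four indices are not full,
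\begin{equation}\label{eq:sup}
\max_iu_i\le Km_*^{-\theta}.
\end{equation}

{\em Step 2: decay.} Fix an index $o$ and put $\rho:=|x_o-x_{i_+}|$, $J:=\lceil3\log_2n\rceil$ and $h:=\rho/(4J)$. By \eqref{eq:sup} it suffices to prove \eqref{eq:onesided} for $i=o$ when $h\geq20\ell$. Let $w:=(u-t)_+$ with $t>0$ to be chosen. Then $(\cL w)_i\le0$ for $i\ne i_+$.

Suppose that $k$ is not full and $|x_k-x_{i_+}|>8\ell$. The connected component of $k$ among the indices that are not full has at most four elements and does not contain $i_+$. By the maximum principle on this component,
\begin{equation}\label{eq:dominate}
w_k\le w_i\quad\text{for some full $i$ with }|x_i-x_k|\le8\ell .
\end{equation}

Let $M(s)$ be the sum of $w_i^2$ over the full $i$ with $x_i\in B(x_o,s)$. For $s+h\le\rho/2$, choose a $(2/h)$-Lipschitz function $\eta:D\to[0,1]$ that equals $1$ on $B(x_o,s)$ and $0$ outside $B(x_o,s+h/2)$. Write $\eta_i:=\eta(x_i)$. Expanding the squares gives the identity
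\begin{equation}\label{eq:ims}
\cE(\eta w)=\sum_i\eta_i^2w_i(\cL w)_i+\sum_{i<j}c_{ij}(\eta_i-\eta_j)^2w_iw_j .
\end{equation}
The first sum is nonpositive. The second involves only points of $B(x_o,s+h/2+2\ell)$. By \eqref{eq:dominate}, the sum of $w_i^2$ over all points of this ball is at most $5M(s+h)$. With \eqref{eq:elliptic} we get $\cE(\eta w)\le Kh^{-2}M(s+h)$. H\"older's inequality, \eqref{eq:sobolev} with $\zeta=\eta w$ and $\beta=2$, and \eqref{eq:level} now yield
\[
M(s)\le\mathcal N(t)^{1/d}\Big(\sum_im_i(\eta_iw_i)^{2/\theta}\Big)^\theta\le K\,t^{-1/(d-2)}h^{-1}M(s+h).
\]
We choose $t$ such that the factor in front of $M(s+h)$ equals $1/2$. Then $t\le Kh^{2-d}\le K\rho^{2-d}$. After $J$ iterations, $M(\rho/4)\le2^{-J}M(\rho/2)\le Kn^{-2}$, because $u\le K$ at full indices. Using \eqref{eq:dominate} if $o$ is not full, we conclude that $u_o\le t+K/n\le K\rho^{2-d}$. This proves \eqref{eq:onesided}.
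\end{proof}

\subsection{First and second order differences}

For $x\in D$ and $t\in[0,1]$, let $\psi(t)$ and $\varphi^{(t)}$ be the weights and the potential of
\begin{equation}\label{eq:path}
\sum_{i=1}^n\delta_{X_i}+t(\delta_x-\delta_{X_1}).
\end{equation}
For $t>0$ we denote the weight of $x$ by $\psi_x(t)$, and we define the {\em insertion cost}
\[
\alpha(x,X):=\int_0^1\psi_x(t)\,dt .
\]

\begin{lemm}\label{lem:path}
Let $X$ be good. Then $|\alpha(x,X)|\le K$. For $t\in[0,1]$, $i\geq2$ and $y\in D$,
\[
|\psi_i(t)-\psi_i(0)|\le K\big(g(X_i,x)+g(X_i,X_1)\big),\qquad|\varphi^{(t)}(y)-\varphi^{(0)}(y)|\le K\big(g(y,x)+g(y,X_1)\big).
\]
\end{lemm}

\begin{proof}
The measures \eqref{eq:path} are regular, so their weights are bounded by $K$. For $t\in(0,1)$, \eqref{eq:derivative} and Proposition \ref{prop:green} bound $\dot\psi_i(t)$ with $m_*=\min\{t,1-t\}$. They also bound the derivative of $\varphi^{(t)}(y)$ for almost every $t$, since the minimum defining $\varphi^{(t)}(y)$ is attained only by points within distance $\ell$ of $y$. The function $m_*^{-\theta}$ is integrable because $\theta<1$.

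It remains to check continuity at $t\in\{0,1\}$. Cell volumes are continuous in the weights. So any limit point of $\psi(t)$ produces the limiting volumes, and the point whose cell has volume zero can be dropped without changing the potential. Continuity now follows from the uniqueness of the weights.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Let $X$ be good. By symmetry we may take $j=1$ and $k=2$. Integrating the last formula in \eqref{eq:derivative} along \eqref{eq:path} with $x=X_1'$ gives
\begin{equation}\label{eq:first}
\Delta_1f(X)=\int_0^1\big(\psi_1(t)-\psi_x(t)\big)\,dt=\alpha(X_1,X^{\{1\}})-\alpha(X_1',X).
\end{equation}
This is at most $K$ in absolute value by Proposition \ref{prop:cells}.

Now let $\Phi(s,t)$ be the value of $F$ at the regular measure $\sum_i\delta_{X_i}+s(\delta_{X_1'}-\delta_{X_1})+t(\delta_{X_2'}-\delta_{X_2})$. The function $\Phi$ is continuous on $[0,1]^2$ and twice continuously differentiable in the interior. By \eqref{eq:derivative}, $\partial_s\partial_t\Phi$ is the difference of the values of $u:=\partial_s\psi$ at $X_2'$ and $X_2$. Proposition \ref{prop:green} applies to $u$ with $x_{i_+}=X_1'$, $x_{i_-}=X_1$ and $m_*=\min\{s,1-s,t,1-t\}$. Since $m_*^{-\theta}$ is integrable over the square and $\Delta_{1,2}f(X)=\iint\partial_s\partial_t\Phi$, the second bound follows. Lemma \ref{lem:good} gives the probability estimate.
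\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Besides Theorem \ref{thm:stab} we need three ingredients. The first is proved in Section \ref{sec:var}.

\begin{prop}\label{prop:var}
There is a constant $\sigma_d^2\in[0,\infty)$ such that $|n^{-1}\Var F_n-\sigma_d^2|\le Cn^{-1/(20d^2)}$ for the cube and for the torus.
\end{prop}

The second is the following bound of Lachi\`eze-Rey and Peccati \cite[Theorem 4.2]{LP}, a version for the Kolmogorov distance of a result of Chatterjee \cite{Ch}. Together with the Efron--Stein inequality it is a second order Poincar\'e inequality for independent samples. For $A\subsetneq[n]$ put $\kappa_A:=\big(\binom n{|A|}(n-|A|)\big)^{-1}$ and
\[
T_A:=\sum_{j\notin A}\Delta_jf(X)\,\Delta_jf(X^A),\qquad T_A':=\sum_{j\notin A}\Delta_jf(X)\,|\Delta_jf(X^A)|.
\]
Let $T:=\frac12\sum_A\kappa_AT_A$ and $T':=\frac12\sum_A\kappa_AT_A'$.

\begin{theo}\label{thm:LP}
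For any measurable $f$ with $\sigma^2:=\Var f(X)\in(0,\infty)$,
\[
\dK\Big(\frac{f(X)-\E f(X)}\sigma,N(0,1)\Big)\le\frac{\sqrt{\Var\E[T|X]}+\sqrt{\Var\E[T'|X]}}{\sigma^2}+\frac1{\sigma^3}\sum_{j=1}^n\sqrt{\E|\Delta_jf(X)|^6}.
\]
\end{theo}

The third ingredient is a lower bound for the variance. It rests on the observation that two very close points lower the cost by moving apart.

\begin{lemm}\label{lem:lower}
We have $\Var F_n\geq n/K$.
\end{lemm}

\begin{proof}
We use coordinates in $[0,L]^d$ for both spaces. Let $\bar y_i$ be the barycenter of the cell of $X_i$ in $\R^d$. The function $f$ is Lipschitz. Moving the points while keeping the cells fixed gives an upper bound for $f$ that is exact at $X$. Therefore $\nabla_{x_i}f(X)=2(X_i-\bar y_i)$ almost surely.

Put $z:=X_1-X_2$. The cells of $X_1$ and $X_2$ are separated by a hyperplane orthogonal to $z$, with the first one on the side towards which $z$ points. If $X$ is good, each of them has volume one and lies in a ball of radius $\ell$. At least half of its volume is then at distance at least $c\ell^{1-d}$ from the hyperplane. Hence
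\begin{equation}\label{eq:repulsion}
(\bar y_1-\bar y_2)\cdot z\geq2\delta|z|,\qquad\text{where }\delta:=c\ell^{1-d}<1 .
\end{equation}

Fix a smooth function $w\geq0$, $w\not\equiv0$, supported in the unit ball. Put $V(z):=z\,w(z/\delta)$ and
\[
\chi(x,y):={\bf1}\{(x+y)/2\in[1,L-1]^d\},\qquad Z:=\sum_{i<j}\chi(X_i,X_j)\,(\operatorname{div}V)(X_i-X_j).
\]
Integrating over the difference of the two points with their midpoint fixed shows that each summand has mean zero. The summands are bounded by $C\,{\bf1}\{|X_i-X_j|\le1\}$, and those with disjoint pairs of indices are independent. Thus $\E Z^2\le Cn$.

With the midpoint of $X_1$ and $X_2$ fixed, $\nabla_zf=z-(\bar y_1-\bar y_2)$. Integration by parts in $z$ and \eqref{eq:repulsion} give
\[
\E[F_nZ]=\binom n2\E\Big[\chi(X_1,X_2)\,w(z/\delta)\big((\bar y_1-\bar y_2)\cdot z-|z|^2\big)\Big]\geq c\,\delta^{d+2}n .
\]
By the Cauchy--Schwarz inequality, $\Var F_n\geq(\E[F_nZ])^2/\E Z^2\geq n/K$.
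\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Fix $A\subsetneq[n]$ and regard $T_A$ as a function of the $2n$ independent points of $X$ and $X'$. Replace one of them, $X_k$ or $X_k'$, by an independent uniform point $X''$. Suppose that $X$, $X'$ and $X^A$ are good. We apply the bounds of Theorem \ref{thm:stab}, which were proved for every good sample, to $X$ and to $X^A$. The summand with $j=k$ changes by at most $K$. A summand with $j\ne k$ changes by at most
\[
K\sum_{z\in\{X_j,X_j'\}}\ \sum_{z'\in\{X_k,X_k',X''\}}g(z,z').
\]
By \eqref{eq:sumg}, $T_A$ changes by at most $KL^2$, and the same holds for $T_A'$. The Efron--Stein inequality yields $\Var T_A+\Var T_A'\le KnL^4$.

Since $\sum_A\kappa_A\le1+\log n$, Minkowski's inequality shows that $\Var T+\Var T'\le KnL^4$. Moreover $\E|\Delta_jf(X)|^6\le K$. By Theorem \ref{thm:LP} and Lemma \ref{lem:lower}, the Kolmogorov distance is at most $K(L^2n^{-1/2}+n^{-1/2})$, as claimed.
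\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Since $\Var F_n=n^{2+4/d}\Var H_n$, the estimate in (a) is Proposition \ref{prop:var}. If $\sigma_d^2$ were zero, $n^{-1}\Var F_n$ would decay polynomially, which contradicts Lemma \ref{lem:lower}. Hence $\sigma_d^2>0$. Part (b) follows from (a), Theorem \ref{thm:exact} and the bound $\dK(N(0,s^2),N(0,\sigma_d^2))\le C|s^2-\sigma_d^2|$.
\end{proof}

\section{Convergence of the variances}\label{sec:var}

We prove Proposition \ref{prop:var} by approximating the insertion cost with a local score that is the same for all $n$ in a dyadic range and for both spaces.

Fix a large integer $N$ and let $N\le n\le2N$. As a stationary reference model we take a sample $\tilde X$ of $N$ uniform points in the torus of volume $N$. All objects belonging to it carry a tilde. We use the same $\ell$ for both models. Put
\[
r:=N^{1/(2d)},\qquad h:=r^{3/4},\qquad R:=r^{1/(2d)},\qquad\varepsilon:=R^{-1/4}=N^{-1/(16d^2)}.
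\]
Each of $r/L$, $r^d/N$, $h/r$ and $R^d/h$ is at most $\varepsilon^2$.

We place disjoint translates of $Q_0:=[0,r)^d$, called {\em windows}, in $D$ so that the uncovered fraction of $D$ is at most $Cr/L$. Fix a window $Q$ and identify it by translation with $Q_0$ in the reference torus. The total variation distance between a binomial law with success probability $p$ and the Poisson law with the same mean is at most $p$. So the restrictions of $X$ and $\tilde X$ to $Q$, viewed as point sets, are both within total variation distance $r^d/N$ of a Poisson process of unit intensity.

We couple the two restrictions maximally, and then complete the two samples independently according to their conditional laws. Let $\Omega_Q$ be the event that both samples are good, that they agree in $Q$, and that $X_1,\tilde X_1\notin Q$. Then $\PP(\Omega_Q^c)\le C\varepsilon^2$.

On $\Omega_Q$ we label the common points in $Q$ as $x_i$ and put $u_i:=\psi_i-\tilde\psi_i$, so that $|u_i|\le K$. Let $Q^{(k)}$ be the set of points of $Q$ at distance more than $kh$ from $\partial Q$. For $x\in Q^{(2)}$ define
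\[
\omega(x):=\max\{|u_i-u_j|:x_i,x_j\in B(x,2R)\}.
\]

\begin{lemm}\label{lem:gradient}
On $\Omega_Q$ we have $\int_{Q^{(2)}}\big(\omega(x)+|v(x)-\tilde v(x)|\big)\,dx\le K\varepsilon^2r^d$.
\end{lemm}

\begin{proof}
For $s\in[0,1]$, let $C_i^s$ be the Laguerre cells in $\R^d$ of the points in $Q$ with weights $\tilde\psi+su$. Every $y\in Q$ at distance more than $\ell$ from $\partial Q$ has one of these points within distance $\ell$, and the weights are bounded by $K$. Hence there is $\ell_1\in[\ell,K]$ such that, for these $y$, the relation $y\in C_i^s$ implies $|y-x_i|\le\ell_1$.

Let $x_i$ be at distance more than $3\ell_1$ from $\partial Q$. Within $B(x_i,2\ell_1)$ the cells $C_i^0$ and $C_i^1$ coincide with $\tilde C_i$ and $C_i$, and by convexity they coincide everywhere. The inequalities defining $C_i^s$ are affine in $(y,s)$, so $C_i^s\supset(1-s)\tilde C_i+sC_i$. By the Brunn--Minkowski inequality $C_i^s$ has volume at least one, and by convexity again $C_i^s\subset B(x_i,\ell_1)$.

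Let $\bar b_{ij}$ and $\bar c_{ij}$ be the averages over $s\in[0,1]$ of the quantities $b_{ij}$ and $c_{ij}$ of these diagrams. The volume of $C_i^s$ equals one at $s=0$ and at $s=1$. Integrating its derivative gives
\[
\sum_j\bar c_{ij}(u_i-u_j)=0,\qquad x_i\in Q^{(1/2)}.
\]
The bounds \eqref{eq:elliptic} hold for $\bar b$ and $\bar c$ at these points, and $Q$ contains at most $(r+2\ell)^d$ points. We use \eqref{eq:ims} for $\bar c$ and $u$, with a $(2/h)$-Lipschitz cutoff that equals $1$ on $Q^{(1)}$ and vanishes outside $Q^{(1/2)}$. It shows that $\sum\bar c_{ij}(u_i-u_j)^2\le Kr^d/h^2$, where the sum runs over the pairs of points in $Q^{(1)}$. By the Cauchy--Schwarz inequality, summing over the same pairs,
\[
\Gamma:=\sum\bar b_{ij}|u_i-u_j|\le Kr^d/h .
\]

Let $x\in Q^{(2)}$ and $s\in[0,1]$. Consider a level $t$ strictly between two values of $u$ in $B(x,2R)$. The union of the cells $C_i^s$ with $u_i>t$ and its complement both have volume at least one in $B(x,3R)$. By the relative isoperimetric inequality, their interface in this ball has area at least $c$. Integrating over $t$ and $s$ gives
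\[
\omega(x)\le C\sum_{x_i,x_j\in B(x,4R)}\bar b_{ij}|u_i-u_j| .
\]
Consequently $\int_{Q^{(2)}}\omega\le CR^d\Gamma\le K\varepsilon^2r^d$.

Finally, as $s$ runs from $0$ to $1$, the point to which $y\in Q^{(2)}$ is assigned changes finitely often. It can jump from $x_i$ to $x_j$ only when the facet $C_i^s\cap C_j^s$ passes through $y$. This facet sweeps out the volume $\bar c_{ij}|u_i-u_j|$. Therefore $\int_{Q^{(2)}}|v-\tilde v|\le\sum\bar c_{ij}|u_i-u_j|\,|x_i-x_j|=\Gamma/2$.
\end{proof}

By Lemma \ref{lem:gradient}, the two sets of weights nearly differ by a constant around a typical location. The next lemma will show that this constant is small. Recall that $\varphi_R=p_R*\varphi$.

\begin{lemm}\label{lem:smooth}
We have $n^{-1}\int_D\E|\varphi_R(x)|\,dx\le K\varepsilon$, and $\E|\tilde\varphi_R(x)|\le K\varepsilon$ for every $x$.
\end{lemm}

\begin{proof}
By the Efron--Stein inequality and Lemma \ref{lem:path}, followed by Young's inequality, \eqref{eq:g} and \eqref{eq:k},
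\[
\Var\varphi_R(x)\le K\int_D\Big(\int_Dk_R(x,y)g(y,z)\,dy\Big)^2dz\le K\|k_R(x,\cdot)\|_{2d/(d+4)}^2\le KR^{2-d/2}\le K\varepsilon^2 .
\]
On a torus, $\E\varphi_R=0$ by translation invariance and the normalization of $\varphi$. This proves the claims for the torus and for the reference model.

For the cube let $S:=\E[v\otimes v]$. The corresponding matrix $\tilde S$ of the reference model is constant, and it is invariant under coordinate reflections. Lemma \ref{lem:gradient}, applied in every window, gives $n^{-1}\int_D|S-\tilde S|\le K\varepsilon^2$. Since $|S|,|\tilde S|\le K$, also $n^{-1}\int_D|S-\tilde S|^2\le K\varepsilon^2$, and the same holds on every reflected copy of $D$. We take expectations in \eqref{eq:stress} with $\tau=R$. As $\E e_s=0$ and $\cR_R\tilde S=0$, we obtain
\[
\|\E\varphi_R-\cR_R(S-\tilde S)\|_\infty\le KR^{-1/2}.
\]
The $L^2$-bound for $\cR_R$ now gives $n^{-1}\int_D|\E\varphi_R|\le K\varepsilon$.
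\end{proof}

For $x\in Q_0$ and a finite set $\mathcal P\subset Q_0$ we define the score
\[
\xi(x,\mathcal P):=\E\big[\tilde\alpha(x,\tilde X)\,{\bf1}\{\tilde X\text{ is good}\}\,\big|\,\tilde X\cap Q_0=\mathcal P\big],
\]
with $\xi:=0$ if $\mathcal P$ has more than $N$ points. It depends on $N$ but not on $n$ or $D$, and $|\xi|\le K$. For $x\in D$ and $\mathcal P\subset D$, let $\xi_D(x,\mathcal P)$ be $\xi$ evaluated in the window containing $x$, and $0$ if there is no such window. We write $X_{-k}$ for the point set of $X$ without $X_k$.

\begin{lemm}\label{lem:score}
We have $\E|\alpha(X_1',X)-\xi_D(X_1',X_{-1})|\le K\varepsilon$.
\end{lemm}

\begin{proof}
Fix a window $Q$ and a point $x\in Q^{(2)}$, and work on $\Omega_Q$. On $B(x,R)$ the function $\tilde\varphi-\varphi$ lies between the smallest and the largest value of $u$ in $B(x,2R)$. The kernel $p_R$ has mass at most $Ce^{-cR}$ outside $B(0,R)$. Hence
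\begin{equation}\label{eq:constant}
\max_{x_i\in B(x,2R)}|u_i|\le\omega(x)+|\varphi_R(x)|+|\tilde\varphi_R(x)|+Ke^{-cR}.
\end{equation}

Now transfer mass $t\in(0,1)$ to $x$ in both models, as in \eqref{eq:path}. In $B(x,2R)$ the two measures have the same atoms, including $x$, with the same masses. Put $u(t):=\psi(t)-\tilde\psi(t)$ on these atoms. We claim that the maximum of $u(t)$ is attained at an atom outside $B(x,R)$.

Suppose instead that the set $I$ of maximizers lies in $B(x,R)$. For $i\in I$, $y\in\tilde C_i$ and every atom $x_j$ in $B(x,2R)$,
\[
|y-x_i|^2-\psi_i(t)\le|y-x_j|^2-\tilde\psi_j(t)-u_i(t)\le|y-x_j|^2-\psi_j(t),
\]
and the last inequality is strict for $j\notin I$. Only atoms in $B(x,2R)$ can have a cell containing $y$. Thus $\tilde C_i\subset C_i$, and since these convex bodies have equal volume, $\tilde C_i=C_i$. The strict inequality then shows that $\bigcup_{i\in I}C_i$ meets no cell $C_j$ with $j\notin I$. This is impossible because $D$ is connected, and the claim follows. The same argument applies to the minimum.

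For the atoms in $B(x,2R)\setminus B(x,R)$, Lemma \ref{lem:path} gives $|u_i(t)-u_i|\le KR^{2-d}$, since $X_1,\tilde X_1\notin Q$. We combine this with the claim and \eqref{eq:constant}, and integrate over $t$:
\[
|\alpha(x,X)-\tilde\alpha(x,\tilde X)|\le\omega(x)+|\varphi_R(x)|+|\tilde\varphi_R(x)|+KR^{2-d}\qquad\text{on }\Omega_Q .
\]
By the construction of the coupling, the conditional expectation of $\tilde\alpha(x,\tilde X){\bf1}\{\tilde X\text{ is good}\}$ given $X$ and $\tilde X\cap Q_0$ is $\xi(x,\tilde X\cap Q_0)$. On $\Omega_Q$ this equals $\xi_D(x,X_{-1})$. Jensen's inequality and $\PP(\Omega_Q^c)\le C\varepsilon^2$ therefore give
\[
\E|\alpha(x,X)-\xi_D(x,X_{-1})|\le\E[\omega(x){\bf1}_{\Omega_Q}]+\E|\varphi_R(x)|+\E|\tilde\varphi_R(x)|+K\varepsilon^2 .
\]
We integrate over $x\in Q^{(2)}$, sum over the windows, and use Lemmas \ref{lem:gradient} and \ref{lem:smooth}. The remaining $x$ form a fraction at most $C\varepsilon^2$ of $D$, and for them the left-hand side is at most $K$.
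\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:var}]
We write $\Var F_n=\E[f(X)(f(X)-f(X'))]$, telescope, and exchange $X_k$ with $X_k'$ in the $k$th term. This gives the well-known identity
\begin{equation}\label{eq:variance}
\Var F_n=\frac12\sum_{k=1}^n\E\big[\Delta_kf(X)\,\Delta_kf(X^{[k-1]})\big].
\end{equation}
By \eqref{eq:first}, Lemma \ref{lem:score} and symmetry, for $Y\in\{X,X^{[k-1]}\}$,
\[
\E\big|\Delta_kf(Y)-\big(\xi_D(X_k,Y_{-k})-\xi_D(X_k',Y_{-k})\big)\big|\le K\varepsilon .
\]
Both terms are bounded by $K$ for good samples. We may thus replace each factor in \eqref{eq:variance} by the corresponding difference of scores, with an error of at most $K\varepsilon$ per summand.

For $t\in[0,1]$ let $\mathcal P_0,\mathcal P_1,\mathcal P_2$ be independent Poisson processes on $Q_0$ with intensities $1-t$, $t$ and $t$. Let $U$ be an independent uniform point of $Q_0$, and put
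\[
\gamma_N(t):=\Cov\big(\xi(U,\mathcal P_0\cup\mathcal P_1),\xi(U,\mathcal P_0\cup\mathcal P_2)\big).
\]
With probability at least $1-C\varepsilon^2$, the points $X_k$ and $X_k'$ fall into two different windows, in which they are then uniformly distributed. The two configurations $Y_{-k}$ consist of $n-k$ common points and of $k-1$ further points each. These three families are independent of each other and of $(X_k,X_k')$.

Let $t\in[(k-1)/n,k/n]$. The restrictions of the three families to the two windows are within total variation distance $Cr^d/n$ of two independent copies of $(\mathcal P_0,\mathcal P_1,\mathcal P_2)$. For two independent copies, half the expected product of the differences of scores equals $\gamma_N(t)$. Summing over $k$, we arrive at
\[
\Big|\frac{\Var F_n}n-\int_0^1\gamma_N(t)\,dt\Big|\le K\varepsilon\le CN^{-1/(20d^2)},\qquad N\le n\le2N,
\]
for the cube and for the torus.

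The integral depends only on $N$. So any two of the numbers $n^{-1}\Var F_n$ with $N\le n\le2N$, for either space, differ by at most $CN^{-1/(20d^2)}$. Summing these bounds along $N,2N,4N,\dots$ shows that both sequences converge to a common finite limit $\sigma_d^2$, at the asserted rate.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKT} M. Ajtai, J. Koml\'os and G. Tusn\'ady, On optimal matchings, {\em Combinatorica} 4 (1984), 259--264.

\bibitem{AST} L. Ambrosio, F. Stra and D. Trevisan, A PDE approach to a 2-dimensional matching problem, {\em Probab. Theory Related Fields} 173 (2019), 433--477.

\bibitem{AHA} F. Aurenhammer, F. Hoffmann and B. Aronov, Minkowski-type theorems and least-squares clustering, {\em Algorithmica} 20 (1998), 61--76.

\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, {\em Comm. Pure Appl. Math.} 40 (1987), 803--847.

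\bibitem{BB} F. Barthe and C. Bordenave, Combinatorial optimization over two random point sets, {\em S\'eminaire de Probabilit\'es XLV}, Springer, 2013, 483--535.

\bibitem{CLPS} S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro, Scaling hypothesis for the Euclidean bipartite matching problem, {\em Phys. Rev. E} 90 (2014), 012118.

\bibitem{Ch} S. Chatterjee, A new method of normal approximation, {\em Ann. Probab.} 36 (2008), 1584--1610.

\bibitem{dBGU} E. del Barrio, E. Gin\'e and F. Utzet, Asymptotics for $L_2$ functionals of the empirical quantile process, with applications to tests of fit based on weighted Wasserstein distances, {\em Bernoulli} 11 (2005), 131--189.

\bibitem{dBL} E. del Barrio and J.-M. Loubes, Central limit theorems for empirical transportation cost in general dimension, {\em Ann. Probab.} 47 (2019), 926--951.

\bibitem{DSS} S. Dereich, M. Scheutzow and R. Schottstedt, Constructive quantization: approximation by empirical measures, {\em Ann. Inst. Henri Poincar\'e Probab. Stat.} 49 (2013), 1183--1203.

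\bibitem{FM} S. Feng and G. Mordant, Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four, arXiv:2609.26597 (2026).

\bibitem{Fi} A. Figalli, {\em The Monge--Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.

\bibitem{GO} A. Gloria and F. Otto, An optimal variance estimate in stochastic homogenization of discrete elliptic equations, {\em Ann. Probab.} 39 (2011), 779--856.

\bibitem{GH} M. Goldman and M. Huesmann, A fluctuation result for the displacement in the optimal matching problem, {\em Ann. Probab.} 50 (2022), 1446--1477.

\bibitem{GHO} M. Goldman, M. Huesmann and F. Otto, Quantitative linearization results for the Monge--Amp\`ere equation, {\em Comm. Pure Appl. Math.} 74 (2021), 2483--2560.

\bibitem{GT} M. Goldman and D. Trevisan, Convergence of asymptotic costs for random Euclidean matching problems, {\em Probab. Math. Phys.} 2 (2021), 341--362.

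\bibitem{KMT} J. Kitagawa, Q. M\'erigot and B. Thibert, Convergence of a Newton algorithm for semi-discrete optimal transport, {\em J. Eur. Math. Soc.} 21 (2019), 2603--2651.

\bibitem{LP} R. Lachi\`eze-Rey and G. Peccati, New Berry--Esseen bounds for functionals of binomial point processes, {\em Ann. Appl. Probab.} 27 (2017), 1992--2031.

\bibitem{LSY} R. Lachi\`eze-Rey, M. Schulte and J. E. Yukich, Normal approximation for stabilizing functionals, {\em Ann. Appl. Probab.} 29 (2019), 931--993.

\bibitem{LPS} G. Last, G. Peccati and M. Schulte, Normal approximation on Poisson spaces: Mehler's formula, second order Poincar\'e inequalities and stabilization, {\em Probab. Theory Related Fields} 165 (2016), 667--723.

\bibitem{Mo} G. Mordant, A central limit theorem for the random assignment problem, arXiv:2608.05123 (2026).

\bibitem{No} J. Nolen, Normal approximation for a random elliptic equation, {\em Probab. Theory Related Fields} 159 (2014), 661--700.

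\bibitem{SY} M. Schulte and J. E. Yukich, Rates of multivariate normal approximation for statistics in geometric probability, {\em Ann. Appl. Probab.} 33 (2023), 507--548.

\bibitem{St} G. Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, {\em Ann. Inst. Fourier} 15 (1965), 189--257.

\bibitem{Su} Z.-Y. Su, A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization, arXiv:2611.31241 (2026).

\end{thebibliography}

\end{document}
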